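# Formal degrees and Plancherel densities for the principal series of tame and wild covering groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\tilde G$ be a Brylinski–Deligne cover of a split reductive group over a non-archimedean local field. We determine the Plancherel measure of $\tilde G$ on every genuine principal series Bernstein component, with no hypothesis on the degree of the cover, the residue characteristic or the inducing character. For semisimple groups we parameterise the discrete series in these components and prove the formal degree formula of Hiraga, Ichino and Ikeda for them. The formula acquires one explicit extra factor, which depends only on the cover and equals $1$ for tame covers. The main tool is a characterisation of the Plancherel trace which does not use types.

## 1. Introduction

Let $F$ be a non-archimedean local field with residue field of cardinality $q$ and characteristic $p$, and let $G$ be a semisimple group over $F$. Hiraga, Ichino and Ikeda [HII] conjectured that a discrete series representation $\pi$ with enhanced Langlands parameter $(\varphi,\rho)$ satisfies
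$$\operatorname{fdeg}(\pi)=\frac{\dim\rho}{|S_\varphi|}\,|\gamma(0,\mathrm{Ad}\circ\varphi,\psi)| .$$
They also predicted a similar expression for the Plancherel density. For representations of unipotent reduction, Opdam [Op2] proved these formulas up to rational constants, and Feng, Opdam and Solleveld [FOS] determined the constants. That work starts from a type, which identifies the Plancherel measure with the spectral measure of the trace of an affine Hecke algebra.

Dong, Gao and Wang [DGW] proposed that the formula should hold for all genuine discrete series of an $n$-fold covering group $\tilde G$. They proved it for Iwahori-spherical representations of tame covers. If $p$ divides $n$, the cover is called *wild*. It need not split over an Iwahori subgroup, and the constructions of types in [TW], [Ka], [KT] concern particular double covers.

We treat the whole principal series of every Brylinski–Deligne cover of a split group. With the notation of Section 2.1, put
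$$D=[Y:Y^\sharp]\prod_{\alpha\in\Phi}n_\alpha\in\mathbb N ,$$
and let $|D|$ be its absolute value in $F$. Our results are as follows.

* **Plancherel measure (Theorem 3.5.1).** On each genuine principal series component, the Plancherel measure of $\tilde G$ is induced from the Iwahori-spherical Plancherel measure of an explicit linear split group. The proportionality constant is $|D|^{-1/2}$ times the ramified part of the adjoint $\gamma$-factor.
* **Formal degrees (Theorem 4.3.1).** If $G$ is semisimple, the discrete series in these components are parameterised by pairs $(\varphi,\rho)$, with $\rho$ an irreducible projective representation of $S_\varphi$, and
$$\operatorname{fdeg}(\pi)=|D|^{-1/2}\,\frac{\dim\rho}{|S_\varphi|}\,|\gamma(0,\mathrm{Ad}\circ\varphi,\psi)|. \tag{1.1}$$

The new factor cannot be omitted. For the double cover of $E_8(\mathbb Q_2)$ it equals $2^{124}$.

The proof replaces the Hecke algebra of a type by the endomorphism algebra of a progenerator. That algebra has no visible trace, and the key step is to identify the Plancherel trace on it. We show that the trace is determined by two properties: its most continuous part is given by the $\mu$-function, and it vanishes far out along dominant rays.

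We do not prove the conjecture in full. Supercuspidal representations of $\tilde G$, and components supported on Levi subgroups other than the torus, are not treated.

## 2. The conjecture of Hiraga, Ichino and Ikeda for covering groups

### 2.1. Covers and their tori

Assume that $F$ contains $n$ distinct $n$-th roots of unity. Fix an embedding $\mu_n\subset\mathbb C^\times$, and let $(a,b)$ be the $n$-th Hilbert symbol. Write $\mathfrak o$, $\varpi$, $v$ for the ring of integers, a uniformiser and the valuation.

Let $G$ be the group of points of a split connected reductive group. Let $T$ be a split maximal torus of rank $r$, with cocharacter lattice $Y$, roots $\Phi$ and Weyl group $W$. Fix a Chevalley system $(x_\alpha)$. Let $\tilde G$ be an $n$-fold Brylinski–Deligne cover, with $W$-invariant quadratic form $Q$ on $Y$ and associated bilinear form $B_Q$. All representations of $\tilde G$ are smooth and genuine.

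We recall the standard relations ([BD], [GG]). Unipotent subgroups have canonical lifts, compatible with conjugation. Put
$$\tilde w_\alpha(a)=\tilde x_\alpha(a)\tilde x_{-\alpha}(-a^{-1})\tilde x_\alpha(a),\qquad \tilde w_\alpha=\tilde w_\alpha(1),\qquad \tilde h_\alpha(a)=\tilde w_\alpha(a)\tilde w_\alpha^{-1}.$$
For $y,y'\in Y$ and $\tilde t\in\tilde T$ we have
$$[\widetilde{y(a)},\widetilde{y'(b)}]=(a,b)^{B_Q(y,y')},\tag{2.1}$$
$$\tilde h_\alpha(a)\tilde h_\alpha(b)=(a,b)^{Q(\alpha^\vee)}\tilde h_\alpha(ab),\qquad \tilde w_\alpha\tilde t\tilde w_\alpha^{-1}=\tilde t\,\tilde h_\alpha(\alpha(t)^{-1}).\tag{2.2}$$

Define
$$Y^\sharp=\{y\in Y: B_Q(y,Y)\subset n\mathbb Z\},\qquad n_\alpha=\frac{n}{\gcd(n,Q(\alpha^\vee))},\qquad \alpha^\sharp=n_\alpha\alpha^\vee,\qquad \alpha^\flat=\alpha/n_\alpha .$$
The dual group $G^\vee$ of $\tilde G$ has maximal torus $T^\vee=\operatorname{Hom}(Y^\sharp,\mathbb C^\times)$, roots $\alpha^\sharp$ and coroots $\alpha^\flat$.

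Let $Z$ be the centre of $\tilde T$, and let $\tilde T^1$ be the preimage of $T(\mathfrak o)$. Each genuine character $\chi$ of $Z$ is the central character of a unique irreducible representation $\sigma_\chi$ of $\tilde T$. Its dimension is $[\tilde T:Z]^{1/2}$.

**Lemma 2.1.1.** *The valuation identifies $Z/(Z\cap\tilde T^1)$ with $Y^\sharp$. The restriction of $\sigma_\chi$ to $\tilde T^1$ is multiplicity free. Each constituent $\sigma_1$ has stabiliser $Z\tilde T^1$ and dimension $|[Y:Y^\sharp]|^{-1/2}$.*

*Proof.* Choose bases $(y_i)$, $(y'_i)$ of $Y$ with $B_Q(y_i,y_j')=b_i\delta_{ij}$, and put $m_i=n/\gcd(n,b_i)$. Then $Y^\sharp=\bigoplus\mathbb Zm_iy_i$.

By (2.1), a lift of $\prod y_i(a_i)$ is central exactly when every $a_i$ is an $m_i$-th power. This gives the first claim. Since $[F^\times:F^{\times m}]=m^2/|m|$ for $m\mid n$, it also gives $\dim\sigma_\chi=\prod m_i|m_i|^{-1/2}$.

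If such a lift commutes with $\tilde T^1$, then each $F(a_i^{1/m_i})$ is unramified, so $m_i\mid v(a_i)$. Hence $Z\tilde T^1$ contains its own centraliser. The Heisenberg representation $\sigma_\chi$ therefore restricts to it as a sum of $[\tilde T:Z\tilde T^1]=\prod m_i$ inequivalent conjugate irreducible representations. ∎

**Lemma 2.1.2.** *The formula $\chi_\alpha(a)=\chi(\tilde h_\alpha(a^{n_\alpha}))$ defines a character of $F^\times$. We have $(w\chi)_{w\alpha}=\chi_\alpha$ and*
$$(s_\alpha\chi)(\widetilde{y(a)})=\chi(\widetilde{y(a)})\,\chi_\alpha(a)^{-\langle\alpha^\flat,y\rangle}\qquad(y\in Y^\sharp).\tag{2.3}$$
*The map $\alpha^\sharp\mapsto\chi_\alpha$ extends to a homomorphism on the root lattice of $G^\vee$.*

*Proof.* The first claim and (2.3) follow from (2.2). Conjugation by $\tilde w_\beta$ sends $\tilde h_\alpha(a^{n_\alpha})$ to $\tilde h_{s_\beta\alpha}(\pm a^{n_\alpha})\tilde h_{s_\beta\alpha}(\pm1)^{-1}$, which equals $\tilde h_{s_\beta\alpha}(a^{n_\alpha})$. This gives the equivariance. It follows that $\chi_{s_\beta\alpha}=\chi_\alpha\chi_\beta^{-\langle\beta^\flat,\alpha^\sharp\rangle}$. So the homomorphism defined on the simple roots has the required value on every root. ∎

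### 2.2. Normalisation of Haar measure

Let $\psi$ be an additive character of $F$ of order zero, and give $\mathfrak o$ volume $1$. We use the corresponding measures on root groups, and the measure on $T$ for which $T(\mathfrak o)$ has volume $(1-q^{-1})^r$.

On the big cell of $G$ we take the product measure $du^-\,dt\,du$. Then $G(\mathfrak o)$ has volume $q^{-\dim G}|G(\mathbb F_q)|$, as in [HII]. The preimage in $\tilde G$ of a subset of $G$ is given the measure of that subset. Let $\nu$ be the resulting Plancherel measure on the genuine unitary dual. For semisimple $G$, its atoms are the discrete series, and $\operatorname{fdeg}(\pi)=\nu(\{\pi\})$.

### 2.3. Langlands parameters

A genuine character $\chi$ of $Z$ has a parameter in Weissman's $L$-group ([We], [GG], [Gao]). We need only its adjoint action and its centraliser, which we define directly.

The Weil group $W_F$ acts on $\mathfrak g^\vee$ through $F^\times$. It acts trivially on $\mathfrak t^\vee$, and by $\chi_\alpha$ on the root space of $\alpha^\sharp$. Put $\Phi_\chi=\{\alpha:\chi_\alpha=1\}$ and $W_\chi=\operatorname{Stab}_W(\chi)$. Let $C_\chi\subset G^\vee$ be generated by $T^\vee$, the root subgroups for $\Phi_\chi$, and representatives of $W_\chi$.

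**Definition 2.3.1.** A *toral parameter* is a pair $\varphi=(\chi,\xi)$, where $\xi:\mathrm{SL}_2(\mathbb C)\to C_\chi^\circ$ is an algebraic homomorphism. We take $\chi$ up to $W$-conjugacy and $\xi$ up to $C_\chi$-conjugacy. We write $\mathrm{Ad}\circ\varphi$ for the resulting representation of $W_F\times\mathrm{SL}_2(\mathbb C)$ on $\mathfrak g^\vee$, and put $S_\varphi=Z_{C_\chi}(\xi)$. We call $\varphi$ *discrete* if $S_\varphi$ is finite.

Thus $\varphi$ is discrete exactly when $C_\chi^\circ$ is semisimple and $\xi$ is distinguished in it. In that case $\chi$ is unitary.

### 2.4. Known results and further comments

We propose (1.1) as the form of the conjecture for all genuine discrete series of $\tilde G$. The closest earlier results are the following.

* For linear groups, the conjecture is known in several families, among them unipotent representations [FOS], classical groups (see [ILM], [BP]), and the principal series of quasi-split groups (Ricci [Ri]).
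* For the metaplectic group, Ichino, Lapid and Mao [ILM] proved a formal degree formula which contains a power of $|2|$. For $\mathrm{Mp}_{2r}$ our factor is $|2|^{-r}$.
* For tame covers, see Savin [Sa] and Wang [Wa] for Hecke algebras, [DGW] for Iwahori-spherical formal degrees, and Le and Zhao [LZ] for depth zero supercuspidal packets.
* For wild double covers, Hecke algebra isomorphisms were found by Takeda and Wood [TW], Karasiewicz [Ka], and Karasiewicz and Takeda [KT].

We use the Bernstein decomposition, the geometric lemma and second adjointness for covers ([BeDe], [KS], [FP], [Li, §2.2]). We also use the intertwining operators and the Plancherel theorem of [Wal], extended to covers by Li [Li, §2].

## 3. The Plancherel formula for a principal series component

### 3.1. The Bernstein component and its trace

Let $\mathcal T$ be the set of genuine characters of $Z$ with a given restriction to $Z\cap\tilde T^1$. It is a torsor under $T^\vee$. Let $A$ be its ring of regular functions, $\mathbb K$ the fraction field of $A$, and $W_{\mathcal T}$ the stabiliser of $\mathcal T$ in $W$.

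Fix a positive system $\Phi^+$, and put
$$\Phi_{\mathcal T}=\{\alpha:\chi_\alpha\text{ is unramified}\},\qquad a(\mathcal T)=\sum_{\alpha>0}a(\chi_\alpha),$$
where $\chi\in\mathcal T$ and $a(\cdot)$ is the conductor exponent. By (2.3), the Weyl group $W^\circ$ of $\Phi_{\mathcal T}$ lies in $W_{\mathcal T}$. We have $W_{\mathcal T}=W^\circ\rtimes\Gamma$, where $\Gamma$ is the stabiliser of $\Phi_{\mathcal T}^+$.

By Lemma 2.1.2, there is a unitary $\chi_0\in\mathcal T$ with $(\chi_0)_\beta=1$ for all $\beta\in\Phi_{\mathcal T}$. We use it to identify $\mathcal T$ with $T^\vee$, compatibly with $W^\circ$. Then $A$ has a basis of monomials $\theta_x$, $x\in Y^\sharp$. For $\beta\in\Phi_{\mathcal T}$, the monomial $\theta_\beta:=\theta_{\beta^\sharp}$ is the function $\chi\mapsto\chi_\beta(\varpi)$.

Let $G^\circ$ be the split $F$-group with cocharacter lattice $Y^\sharp$ and coroots $\beta^\sharp$, $\beta\in\Phi_{\mathcal T}$. Its dual group is a subgroup $H^\vee\subset G^\vee$. An Iwahori subgroup $I^\circ$ of $G^\circ$ has volume $(1-q^{-1})^rq^{-|\Phi_{\mathcal T}^+|}$.

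Put $\Sigma=\operatorname{c-Ind}_{\tilde T^1}^{\tilde T}\sigma_1$. By Lemma 2.1.1, $\operatorname{End}(\Sigma)=A$, and $\Sigma$ is a free $A$-module with fibres $\sigma_\chi$. Let $B$ be the Borel subgroup with roots $-\Phi^+$, and let $i_B$ denote normalised induction. Put
$$P=i_B(\Sigma),\qquad H=\operatorname{End}_{\tilde G}(P)^{\mathrm{op}}\supset A .$$
Then $P$ is a progenerator of the Bernstein component of $\mathcal T$. The functor $M(\pi)=\operatorname{Hom}(P,\pi)$ identifies this component with the category of $H$-modules.

For an endomorphism $h$ of any finitely generated projective representation $V$, put
$$\tau(h)=\int\operatorname{tr}\big(h\mid\operatorname{Hom}(V,\pi)\big)\,d\nu(\pi).$$
We have $\tau(hh')=\tau(h'h)$ for morphisms $h,h'$ in opposite directions. Suppose $V$ is compactly induced from $K\times\mu_n$, with $K$ compact open and acting trivially. Then $h$ is a compactly supported function on $\tilde G$, and $\tau(h)$ is its value at $1$.

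### 3.2. The $\mu$-function

For Borel subgroups containing $T$, let $J_{B'|B}$ be the standard rational intertwining operators. They satisfy
$$J_{B''|B'}J_{B'|B}=\Big(\prod j_\alpha\Big)J_{B''|B},\tag{3.1}$$
where $j_\alpha\in\mathbb K$, and $\alpha$ runs over the roots of $B$ and $B''$ which are not roots of $B'$.

Put $c(z)=(1-z/q)/(1-z)$. For a character $\omega$ of $F^\times$, define
$$j(\omega)=\begin{cases}c(z)c(z^{-1}),\quad z=\omega(\varpi),&\omega\text{ unramified},\\ q^{-a(\omega)},&\omega\text{ ramified}.\end{cases}$$
The following computation is essentially due to Goldberg and Szpruch [GS] and Szpruch [Sz]. We include a proof because the constant matters.

**Proposition 3.2.1.** *We have $j_\alpha(\chi)=|n_\alpha|\,j(\chi_\alpha)$. If $\alpha\notin\Phi_{\mathcal T}$, the intertwining operator across the wall $\alpha$ is an isomorphism over $A$.*

*Proof.* We work in the rank one Levi subgroup and drop the index $\alpha$. Put $m=n_\alpha$, $k(y)=\sigma_\chi(\tilde h(y))$ and $d^\times y=dy/|y|$.

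The scalar $j_\alpha$ is the composite of the operator $f\mapsto\int f(\tilde w^{-1}\tilde x(u)\,\cdot)\,du$ and the operator $f\mapsto\int f(\tilde w\tilde x(u)\,\cdot)\,du$. Describe $f$ by the function $u\mapsto f(\tilde w\tilde x(u))$. We have
$$\tilde w^{-1}\tilde x(1/y)\tilde w=\tilde x(-y)\tilde h(y)\tilde w\,\tilde x(-y),\qquad \tilde w\tilde h(y)\tilde w=\tilde h(-y)^{-1}.$$
So the two operators are convolution with $k(y)\,d^\times y$ and with $k(-y)^{-1}d^\times y$ respectively.

The character $\chi_\alpha$ is trivial on $\mu_m$, so $\chi_\alpha=\omega^m$ for some $\omega$. By (2.2), $k_0=\omega^{-1}k$ is a function on $\mathcal A=F^\times/F^{\times m}$. Expand it in characters $\eta$ of $\mathcal A$:
$$k_0=\sum_\eta a_\eta\eta,\qquad k_0^{-1}=\sum_\eta b_\eta\eta^{-1}.$$
The pairing $(y,t)^{Q(\alpha^\vee)}$ is non-degenerate on $\mathcal A$. Hence
$$b_\eta a_\eta=|\mathcal A|^{-2}\sum_{y,t\in\mathcal A}(y,t)^{-Q(\alpha^\vee)}k_0(t)\eta(t)^{-1}=|\mathcal A|^{-1}.$$

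Apply the operators to Schwartz functions whose Fourier transform vanishes near $0$. On Fourier transforms, convolution with $\omega(y)d^\times y$ is multiplication by $\omega(\lambda)^{-1}g(\omega)$, where $g(\omega)=\int\omega\psi\,d^\times y$ is Tate's integral. It satisfies $\omega(-1)g(\omega)g(\omega^{-1})=j(\omega)$. The product of our two multipliers is $j_\alpha$ for every $\lambda$. Averaging over $\lambda\in\mathcal A$ removes the cross terms and gives
$$j_\alpha=|\mathcal A|^{-1}\sum_\eta j(\omega\eta).$$

For $|\omega(\varpi)|>1$, summation of geometric series gives
$$j(\omega)=(1-q^{-1})\int_{F^\times}v(1-t)\,\omega(t)\,d^\times t .$$
Averaging over $\eta$ restricts this integral to $F^{\times m}$. Substitute $t=a^m$. This map is $m$-to-one and has Jacobian $|m|$, and $v(1-a^m)=\sum_{\zeta\in\mu_m}v(1-\zeta a)$. We obtain $j_\alpha=|m|\,j(\chi_\alpha)$.

The only possible poles of the intertwining operator come from $\int_{|y|\le\epsilon}k(y)\,d^\times y$. This integral vanishes if $\chi_\alpha$ is ramified. The operator is then regular, and it is invertible because $j_\alpha$ is a non-zero constant. ∎

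### 3.3. The Hecke algebra

Our description of $H$ follows the method of Heiermann [He2] and Solleveld [So2].

For $w\in W_{\mathcal T}$, the conjugate of $\Sigma$ by a representative of $w$ is isomorphic to $\Sigma$. The isomorphism is unique up to $A^\times$. Combining it with the standard intertwining operator gives a rational endomorphism of $P$. We index these as $J_w$, with $J_wa=w(a)J_w$ for $a\in A$.

By the geometric lemma, the Jacquet module of $P$ is filtered by the conjugates of $\Sigma$, according to the Bruhat order. These conjugates are projective, so $H$ is free over $A$ of rank $|W_{\mathcal T}|$. The functional defining $J_w$ is supported on the closure of one Bruhat cell, and on that cell it gives the isomorphism of the geometric lemma. Hence $H\subset\bigoplus_w\mathbb KJ_w$, and $H$ has an $A$-basis
$$b_w\in A^\times J_w+\sum_{w'<w}\mathbb KJ_{w'}\qquad(w\in W_{\mathcal T}).\tag{3.2}$$
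By triangularity, any family in $H$ of this shape is a basis. Also $\mathcal Z=A^{W_{\mathcal T}}$ is central in $H$.

Put $\ell(w)=\#\{\beta\in\Phi_{\mathcal T}^+:w\beta<0\}$. Formula (3.1) and Proposition 3.2.1 have three consequences:

1. $J_wJ_{w'}\in A^\times J_{ww'}$ whenever $\ell(ww')=\ell(w)+\ell(w')$.
2. $J_\gamma\in H^\times$ for $\gamma\in\Gamma$.
3. We may replace $\Phi^+$ by any positive system containing $\Phi_{\mathcal T}^+$, without changing $H$, $A$, $\tau$ or the sets $A^\times J_w$.

**Proposition 3.3.1.** *The subalgebra $H^\circ=H\cap\bigoplus_{w\in W^\circ}\mathbb KJ_w$ is isomorphic to the Iwahori–Hecke algebra of $G^\circ$, with Bernstein subalgebra $A$. Moreover $H=\bigoplus_{\gamma\in\Gamma}H^\circ J_\gamma$.*

*Proof.* **Generators.** Let $\beta$ be simple in $\Phi_{\mathcal T}^+$, and put $s=s_\beta$, $\theta=\theta_\beta$. By (3), we may assume that $\beta$ is simple in $\Phi^+$. Then we may take $b_s=J_s+f$ with $f\in\mathbb K$. By Proposition 3.2.1,
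$$J_s^2=u\,\frac{(q-\theta)(q-\theta^{-1})}{(1-\theta)(1-\theta^{-1})}$$
for an $s$-invariant $u\in A^\times$. Now
$$b_s^2=(f+s(f))\,b_s+J_s^2-f\,s(f).$$
So $f+s(f)$ and $J_s^2-f\,s(f)$ lie in $A$. Therefore $g=(1-\theta^{-1})f$ is integral over $A$, and hence lies in $A$.

The reflection $s$ fixes the divisor $\mathcal D=\{\theta=1\}$ pointwise. It follows that $g^2=(q-1)^2u$ on $\mathcal D$. In particular $g$ is invertible on $\mathcal D$.

Multiply $b_s$ by a unit of $A$ so that $g=q-1$ on the component of $\mathcal D$ through $\chi_0$. Then $u$ is an $s$-invariant monomial which equals $1$ on that component, so $u=1$. If $\mathcal D$ has a second component, then $\beta^\sharp\in2Y^\sharp$ and $g=\pm(q-1)$ there. Multiplication by $\theta_{\beta^\sharp/2}$ corrects the sign and preserves $u=1$.

Thus $f-(q-1)/(1-\theta^{-1})\in A$, and
$$T_\beta:=J_s+\frac{q-1}{1-\theta^{-1}}\in H .$$
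Put $R_\beta=\frac{1-\theta}{q-\theta}J_s$. Then
$$R_\beta^2=1,\qquad T_\beta-q=\frac{q-\theta}{1-\theta}\,(R_\beta-1).\tag{3.3}$$

**Braid relations.** Let $\beta\ne\beta'$ be simple in $\Phi_{\mathcal T}^+$, and let $m$ be the order of $s_\beta s_{\beta'}$. By (1), the two alternating products of $m$ factors $R_\beta$, $R_{\beta'}$ differ by a unit of $A$. Hence $u'=(R_\beta R_{\beta'})^m\in A^\times$.

The exponent of the monomial $u'$ is fixed by $s_\beta s_{\beta'}$ and negated by $s_\beta$. It is therefore zero, and $u'$ is a constant.

Localise at the maximal ideal of $\mathcal Z$ below $\chi_0$. There all $q-\theta_\beta$ are invertible. Let $\mathfrak m\subset A$ be the ideal of $\chi_0$. By (3.3), $R_\beta$ and $R_{\beta'}$ lie in $1+\mathfrak mH$ after localisation. So does $u'$, and hence $u'=1$.

**Conclusion.** The $R_\beta$ define a homomorphism $w\mapsto R_w$ on $W^\circ$. Formula (3.3) is Lusztig's embedding of the affine Hecke algebra with parameter $q$ into $\mathbb K\rtimes W^\circ$ [Lu1, §5]. So $A$ and the $T_\beta$ generate the Iwahori–Hecke algebra of $G^\circ$.

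If $w'<w$ in the Bruhat order of $W^\circ$, then $w'\gamma<w\gamma$ in that of $W$. Indeed, for $\beta\in\Phi_{\mathcal T}^+$ the roots $w^{-1}\beta$ and $(w\gamma)^{-1}\beta$ have the same sign. Hence the elements $T_wJ_\gamma$ have the shape (3.2), and they form a basis of $H$. ∎

In particular each $J_\gamma$ normalises $H^\circ$. We write $h^\circ$ for the component of $h\in H$ in $H^\circ$.

### 3.4. A formula for the trace

Let $\tau^\circ$ be the standard trace of $H^\circ$. In the Iwahori–Matsumoto basis it is given by $\tau^\circ(T_w)=\delta_{w,1}$. Define
$$\tau_0(h)=\frac{|D|^{-1/2}q^{a(\mathcal T)}}{\operatorname{vol}(I^\circ)}\,\tau^\circ(h^\circ).$$
We shall prove that $\tau=\tau_0$. For linear groups, Heiermann [He1] gave a related contour integral formula for the trace, by a different method.

**Lemma 3.4.1.** *There is a $z\in\mathcal Z$, a product of binomials $\theta_x-c$ with $x\neq0$ and $c\in\mathbb C^\times$, such that $\tau(zh)=\tau_0(zh)$ for all $h\in H$.*

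*Proof.* By the Plancherel theorem, the restriction of $\nu$ to our component is a sum over finitely many series. The series attached to $\tilde T$ contributes
$$|W|^{-1}\int\Theta_{i_B(\sigma)}\prod_{\alpha>0}j_\alpha(\sigma)^{-1}\,d\nu_{\tilde T}(\sigma).$$
Here $\nu_{\tilde T}$ is the Plancherel measure of $\tilde T$. The constants $c(G|T)$ and $\gamma(G|T)$ of [Wal] and [Li] disappear because $dg=du^-dt\,du$.

The cuspidal supports of the other series lie in finitely many hypersurfaces $\theta_x=c$. Choose $z$ to vanish on these. Choose it also to clear the denominators of the $j_\alpha^{-1}$, and those of the coefficients of the $b_w$.

Let $h_1\in\mathbb K$ be the coefficient of $J_1=1$ in $h$. For generic $t\in\mathcal T$, the module $M(i_B\sigma_t)$ has the distinct weights $wt$, $w\in W_{\mathcal T}$. So $h$ has trace $\sum_wh_1(wt)$ on it.

Apply Fourier inversion on $\tilde T$ to the idempotent of $\sigma_1$. This shows that the unitary part $\mathcal T_u$ of $\mathcal T$ has $\nu_{\tilde T}$-mass $\dim\sigma_1/(1-q^{-1})^r$. With $dt$ the Haar probability measure, we get
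$$\tau(zh)=\frac{\dim\sigma_1}{(1-q^{-1})^r}\int_{\mathcal T_u}z\,h_1\prod_{\alpha>0}j_\alpha^{-1}\,dt .$$

On the other hand, Opdam's trace formula ([Op1], recalled in [Op2, §3.4]) says that
$$\tau^\circ(h^\circ)=q^{-|\Phi_{\mathcal T}^+|}\int_{t_0\mathcal T_u}h_1\prod_{\beta\in\Phi^+_{\mathcal T}}\big(c(\theta_\beta)c(\theta_\beta^{-1})\big)^{-1}dt ,$$
where $t_0$ lies far out in a Weyl chamber. After multiplication by $z$ the integrand is a Laurent polynomial, so the contour can be moved to $\mathcal T_u$. Lemma 2.1.1 and Proposition 3.2.1 show that the two constants agree. ∎

**Lemma 3.4.2.** *Let $x\in Y^\sharp$ be non-zero and dominant for $\Phi_{\mathcal T}^+$, and let $h\in H$. Then $\tau(\theta_{knx}h)=\tau_0(\theta_{knx}h)=0$ for all large $k$.*

*Proof.* The element $\theta_{knx}$ is a multiple of the Iwahori–Matsumoto basis element $T_{knx}$. This gives the assertion for $\tau_0$.

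For $\tau$, we may assume by (3) that $x$ is dominant for $\Phi^+$. Let $L$ be the centraliser of $x$, and let $LN$ be the parabolic subgroup with $N$ generated by positive root groups. Let $LN^-\supset B$ be its opposite. A lift $\tilde a$ of $x(\varpi^n)$ is central in $\tilde L$, by (2.1). We have $P=i_{LN^-}(P_L)$, where $P_L$ is the analogous progenerator for $\tilde L$. Up to a scalar, $\theta_{nx}$ is induced by the action of $\tilde a$ on $P_L$.

Choose a small compact open subgroup $K=K_{N^-}K_LK_N$ of $\tilde G$ with an Iwahori decomposition. Let $V$ and $V_L$ be the genuine representations of $\tilde G$ and $\tilde L$ which represent the functors of $K$-invariants and $K_L$-invariants. Put $V'=i_{LN^-}(V_L)$, and let $\zeta\in\operatorname{End}(V')$ be induced by $\tilde a$.

For small $K$, the module $P_L$ is a summand of a finite power of $V_L$. It is therefore enough to show that $\tau(\zeta^kh')=0$ for each $h'\in\operatorname{End}(V')$ and large $k$.

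By second adjointness, $\operatorname{Hom}(V',\pi)=(r_N\pi)^{K_L}$, where $r_N$ is the Jacquet functor. The natural map $\pi^K\to(r_N\pi)^{K_L}$ is thus induced by a morphism $\iota:V'\to V$. Let $t\in\operatorname{End}(V)$ correspond to $e_K\tilde ae_K$. Then $t^k$ corresponds to $e_K\tilde a^ke_K$, and $t\iota=c\,\iota\zeta$ for a constant $c\ne0$.

By Jacquet's lemma, any vector in $(r_N\pi)^{K_L}$ is moved into the image of $\pi^K$ by some power of $\tilde a$. Apply this to the identity of $V'$. We obtain $\iota':V\to V'$ and $b\geq 0$ with $\iota'\iota=\zeta^b$. Hence
$$\tau(\zeta^{k+b}h')=c^{-k}\,\tau(t^k\,\iota h'\iota').$$
Up to the factor $c^{-k}$, this is the value at $1$ of the convolution of $e_K\tilde a^ke_K$ with a fixed compactly supported function. It vanishes for large $k$. ∎

**Theorem 3.4.3.** *We have $\tau=\tau_0$.*

*Proof.* Put $\Lambda=\tau-\tau_0$. Then $\Lambda(hh')=\Lambda(h'h)$ for $h\in H^\circ$ and $h'\in H$. So
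$$I=\{h\in H^\circ:\Lambda(hH)=0\}$$
is a two-sided ideal of $H^\circ$. By Lemma 3.4.1 it contains $z$.

Suppose that $I\ne H^\circ$. Then the zero set $X\subset\mathcal T$ of $I\cap A$ is non-empty. Let $X_0$ be an irreducible component of maximal dimension. Since $z\in I$, some $\theta_x$ with $x\ne0$ is constant on $X_0$.

We claim that $X_0$ and $x$ can be chosen with $x$ dominant for $\Phi_{\mathcal T}^+$. Let $\beta$ be simple with $\langle\beta^\flat,x\rangle<0$. If $\theta_\beta$ is constant on $X_0$, then so is $\theta_{s_\beta x}$.

Suppose instead that $\theta_\beta$ is not constant on $X_0$. The element $(1-\theta_\beta^{-1})J_{s_\beta}$ lies in $H^\circ$ and has square $(q-\theta_\beta)(q-\theta_\beta^{-1})$. Multiplying by it on both sides, we see that
$$a\in I\cap A\ \Longrightarrow\ s_\beta(a)(q-\theta_\beta)(q-\theta_\beta^{-1})\in I\cap A .$$
Hence $s_\beta X_0\subset X$. This is again a component of maximal dimension, and $\theta_{s_\beta x}$ is constant on it.

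In both cases we may replace $x$ by $s_\beta x$. After finitely many steps $x$ is dominant, which proves the claim.

Let $c\ne0$ be the value of $\theta_x$ on $X_0$. The prime ideal of $X_0$ is an associated prime of $A/(I\cap A)$. So there is an $a\in A\setminus I$ with $(\theta_x-c)a\in I$. For every $h\in H$ and every $k\ge0$ we have
$$\Lambda(\theta_{knx}\,ah)=c^{kn}\Lambda(ah).$$
By Lemma 3.4.2, the left side vanishes for large $k$. Thus $a\in I$, a contradiction. ∎

### 3.5. Spectral decomposition of $\tau$

Let $\nu^\circ$ be the Plancherel measure of $G^\circ$, restricted to Iwahori-spherical representations and viewed as a measure on simple $H^\circ$-modules. For an $H$-module of finite length, let $[\,\cdot\,]$ denote the counting measure of its composition factors, with multiplicities.

**Theorem 3.5.1.** *On the Bernstein component of $\mathcal T$, identified with the category of $H$-modules, we have*
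$$\nu=\frac{|D|^{-1/2}\,q^{a(\mathcal T)}}{|\Gamma|}\int\big[\operatorname{Ind}_{H^\circ}^H\delta\big]\,d\nu^\circ(\delta).\tag{3.4}$$

*Proof.* Call the right side $\nu'$. We have
$$\operatorname{tr}(h\mid\operatorname{Ind}\delta)=\sum_{\gamma\in\Gamma}\operatorname{tr}\big((J_\gamma^{-1}hJ_\gamma)^\circ\mid\delta\big).$$
The measure $\nu^\circ$ decomposes $\tau^\circ/\operatorname{vol}(I^\circ)$. Since $\tau_0=\tau$ is a trace on $H$, it follows that $\nu$ and $\nu'$ both decompose $\tau$ into characters.

Unitary representations are isomorphic to their Hermitian duals. So the central characters in the supports of both measures lie in a compact subset $\Xi$ of
$$\{W_{\mathcal T}t:\ \bar t^{-1}\in W_{\mathcal T}t\}.$$
On $\Xi$, the algebra $\mathcal Z$ separates points and is stable under complex conjugation. It is therefore dense in $C(\Xi)$.

Apply both decompositions to $z'h$, for all $z'\in\mathcal Z$. We find that, for each $h$, the measures $\operatorname{tr}(h\mid\cdot)\,\nu$ and $\operatorname{tr}(h\mid\cdot)\,\nu'$ have the same image on $\Xi$. The fibres over $\Xi$ are finite, characters of simple modules are linearly independent, and $H$ has countable dimension. Disintegration over $\Xi$ gives $\nu=\nu'$. ∎

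For a bounded toral parameter in this component, $\mathfrak g^\vee/\mathfrak h^\vee$ has no inertia invariants and has Artin conductor $2a(\mathcal T)$. Hence
$$q^{a(\mathcal T)}=|\gamma(0,\mathfrak g^\vee/\mathfrak h^\vee,\psi)|.\tag{3.5}$$
By [FOS], the density of $\nu^\circ$ is given by the $\gamma$-factors of $\mathfrak h^\vee$. So (3.4) expresses the Plancherel density of $\tilde G$ through adjoint $\gamma$-factors.

If $\Phi_{\mathcal T}=\Phi$, then $\Gamma=1$ and $G^\circ$ has dual group $G^\vee$. In this case we obtain a Shimura correspondence which multiplies the Plancherel measure by exactly $|D|^{-1/2}$.

## 4. Enhanced parameters and formal degrees. Main result

From now on $G$ is semisimple. Fix a unitary $\chi\in\mathcal T$. Write $W_\chi=W(\Phi_\chi)\rtimes\Gamma_\chi$, where $\Gamma_\chi\cong\pi_0(C_\chi)$ preserves $\Phi_\chi^+$. Put $\Gamma_\chi^\circ=\Gamma_\chi\cap W^\circ$.

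Let $\mathbb H$ be the graded Hecke algebra of $C_\chi^\circ$ with parameter $\log q$. For a finite dimensional $A$-module $M$, let $M_\chi$ be the sum of the generalised weight spaces whose weights have unitary part $\chi$.

### 4.1. Reduction to a graded Hecke algebra

**Proposition 4.1.1.** *There is a $2$-cocycle $\kappa_\chi$ on $\Gamma_\chi$, trivial on $\Gamma_\chi^\circ$, with the following properties.*

*(a) The functor $M\mapsto M_\chi$ is an equivalence from finite dimensional $H$-modules whose weights have unitary parts in $W_{\mathcal T}\chi$, to finite dimensional modules over $\mathbb H\rtimes_{\kappa_\chi}\Gamma_\chi$ with real weights. It extends Lusztig's functor for $H^\circ$.*

*(b) The order of the class of $\kappa_\chi$ divides $\dim\sigma_\chi$. In particular the class is trivial if $n$ is prime to $|W|$.*

*Proof.* Let $\mathcal O$ be the ring of holomorphic functions on a thin invariant tube around $W_{\mathcal T}\chi\cdot T^\vee_{>0}$. Extend scalars from $A$ to $\mathcal O$. Let $e_{\chi'}$ be the idempotent of the component through $\chi'$, and put $e=e_\chi$.

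Lusztig's reduction theorems for $H^\circ$ ([Lu1, §§8, 9], in the analytic form of [So1, §2.1]) give the following.

* If $w\in W^\circ$ and $w\Phi_{\chi'}^+\subset\Phi^+$, then $R_w$ defines an invertible element from $e_{\chi'}$ to $e_{w\chi'}$.
* There is an isomorphism $eH^\circ_{\mathcal O}e\cong\mathbb H_{\mathcal O}\rtimes\Gamma_\chi^\circ$. It sends $\theta_x/\theta_x(\chi)$ to $\exp(x)$, and sends the $R_w$ to the normalised intertwiners of the graded algebra. For $w\in\Gamma_\chi^\circ$, the image of $R_w$ is $w$.

Put $R_{w\gamma}=R_wJ_\gamma$ for $w\in W^\circ$ and $\gamma\in\Gamma$. By property (1) of Section 3.3, the sets $A^\times R_w$, $w\in W_{\mathcal T}$, together form a group. Since the $J_\gamma$ are units of $H$, the first statement above holds for all $w\in W_{\mathcal T}$. Hence $H_{\mathcal O}$ is Morita equivalent to $eH_{\mathcal O}e$. The latter is free over $eH^\circ_{\mathcal O}e$ on the units $R_we$, where $w$ runs over representatives of $\Gamma_\chi/\Gamma_\chi^\circ$.

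The exponents of the monomials $R_wR_{w'}R_{ww'}^{-1}$ form a $2$-cocycle of $W_\chi$ with values in $Y^\sharp$. It vanishes on $W_\chi\cap W^\circ$. Over $\mathbb Q$, it is the coboundary of a cochain $(y_w)$. The restriction of $(y_w)$ to $W_\chi\cap W^\circ$ is a $1$-cocycle, and hence a coboundary. So we may assume that this restriction is zero.

The elements $R'_w=\exp(-y_w)R_we$ then multiply by a scalar cocycle. Let $\kappa_\chi$ be its restriction to $\Gamma_\chi$.

Let $w\in\Gamma_\chi$, and let $\beta$ be simple in $\Phi_\chi^+$. Conjugation by $R'_w$ sends $R_{s_\beta}e$ to $\pm R_{s_{w\beta}}e$, because both are involutions. The element
$$\frac{q-\theta_\beta}{1-\theta_\beta}\,(R_{s_\beta}-1)e$$
lies in $\mathbb H_{\mathcal O}$, and so does its analogue for $w\beta$. If the sign were negative, the function $(q-\theta_{w\beta})/(1-\theta_{w\beta})$ would lie in $eH_{\mathcal O}e$. This is impossible, since it has a pole at $\chi$. So $R'_w$ acts on $\mathbb H_{\mathcal O}$ by the diagram automorphism $w$. This proves (a).

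For (b), consider the Whittaker coinvariants of $P$, on which $H$ acts. Only the open Bruhat cell contributes to them (Rodier's argument). So they form a free $A$-module of rank $\dim\sigma_\chi$. The $R'_w$, $w\in\Gamma_\chi$, act on its fibre at $\chi$. Taking determinants gives the first assertion. The second follows because $\dim\sigma_\chi$ divides a power of $n$, while $|\Gamma_\chi|$ divides $|W|$. ∎

### 4.2. The Iwahori-spherical discrete series

Suppose that $C_\chi^\circ$ is semisimple, and let $\varphi=(\chi,\xi)$ be discrete. We may assume that $\xi$ maps the diagonal torus into $T^\vee$. Put
$$t_\varphi=\chi\cdot\xi(\operatorname{diag}(q^{1/2},q^{-1/2}))\in\mathcal T,\qquad S_0=Z_{C_\chi^\circ}(\xi).$$
Via $\chi_0$, the pair $\varphi$ is also a discrete unramified parameter for $G^\circ$. Its centraliser in $H^\vee$ is $S^\circ=S_\varphi\cap H^\vee$.

Let $E_\xi$ be the standard $\mathbb H$-module on the homology of the Springer fibre of $\xi$, normalised so that it is tempered. We use the following known results.

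**(K1)** ([KL], [Lu2].) As a module for $S_0\times\mathbb H$, we have $E_\xi=\bigoplus\rho_0\otimes M_{\xi,\rho_0}$. The $M_{\xi,\rho_0}$ are pairwise inequivalent simple modules. As $\xi$ varies, they exhaust the discrete series of $\mathbb H$ with real weights. Their central character is that of $t_\varphi$, and it determines the $C_\chi^\circ$-class of $\xi$. We say that the representations $\rho_0$ which occur are of *Springer type*.

**(K2)** ([AMS].) The construction is functorial. So $S_\varphi$ acts on $E_\xi$, and an element with image $w\in\Gamma_\chi$ acts semilinearly for the automorphism $w$ of $\mathbb H$.

**(K3)** ([Re], [AMS], [FOS]; see also [Op2, §3.8].) Let $\delta$ be a simple $H^\circ$-module with $\delta_\chi\neq0$. It is a discrete series exactly when $C_\chi^\circ$ is semisimple and $\delta_\chi$ is a sum of modules $M_{\xi,\rho_0}$. If its central character is $W^\circ t_\varphi$, its enhancement has the dimension of $\operatorname{Hom}_{\mathbb H}(E_\xi,\delta_\chi)$, and
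$$\nu^\circ(\{\delta\})=\frac{\dim\operatorname{Hom}_{\mathbb H}(E_\xi,\delta_\chi)}{|S^\circ|}\,|\gamma(0,\mathfrak h^\vee,\psi)| .\tag{4.1}$$

We pull $\kappa_\chi$ back along $S_\varphi\to\Gamma_\chi$. An *enhancement* of $\varphi$ is an irreducible $\kappa_\chi$-projective representation of $S_\varphi$ whose restriction to $S_0$ is a sum of representations of Springer type.

### 4.3. Main Theorem

**Theorem 4.3.1.** *Let $G$ be a split semisimple group over a non-archimedean local field, and let $\tilde G$ be any Brylinski–Deligne cover.*

*(a) The genuine discrete series of $\tilde G$ with cuspidal support on $\tilde T$ are in bijection with the classes of pairs $(\varphi,\rho)$, where $\varphi$ is a discrete toral parameter and $\rho$ is an enhancement. The representation $\pi$ attached to $(\varphi,\rho)$ has cuspidal support $\sigma_{t_\varphi}$.*

*(b) Its formal degree is*
$$\operatorname{fdeg}(\pi)=\Big|[Y:Y^\sharp]\prod_{\alpha\in\Phi}n_\alpha\Big|^{-1/2}\ \frac{\dim\rho}{|S_\varphi|}\ |\gamma(0,\mathrm{Ad}\circ\varphi,\psi)| .$$

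*Proof.* (a) Let $\pi$ be irreducible in the component of $\mathcal T$, and put $M=M(\pi)$. By Clifford theory, $M|_{H^\circ}$ is semisimple and its constituents form one $\Gamma$-orbit. Moreover $[\operatorname{Ind}\delta:M]=[M|_{H^\circ}:\delta]$. Taking atoms in (3.4) gives
$$\nu(\{\pi\})=\frac{|D|^{-1/2}q^{a(\mathcal T)}}{|\Gamma|}\sum_\delta\,[M|_{H^\circ}:\delta]\;\nu^\circ(\{\delta\}).\tag{4.2}$$

Choose $\chi$ with $M_\chi\ne0$. The trace $\tau^\circ$ is invariant under conjugation by the $J_\gamma$, by Theorem 3.4.3. Hence so is $\nu^\circ$. By (4.2) and (K3), $\pi$ is therefore a discrete series exactly when $M_\chi$ contains some $M_{\xi,\rho_0}$ with $(\chi,\xi)$ discrete. The class of $\varphi=(\chi,\xi)$ is then determined by $\pi$. Put
$$\rho=\operatorname{Hom}_{\mathbb H}(E_\xi,M_\chi).$$
For $s\in S_\varphi$ with image $w\in\Gamma_\chi$, define $s\cdot f=R'_w\circ f\circ s^{-1}$. By (K2), this is a $\kappa_\chi$-projective representation of $S_\varphi$.

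By (K1), the functor $\operatorname{Hom}_{\mathbb H}(E_\xi,\cdot)$ is an equivalence from sums of the modules $M_{\xi,\rho_0}$ to sums of representations of $S_0$ of Springer type. Here we use that Springer type is stable under duality, because the action of $S_0$ is defined over $\mathbb Q$.

The group $\Gamma_\xi=S_\varphi/S_0$ is the stabiliser in $\Gamma_\chi$ of the class of $\xi$. By (K2), the equivalence is compatible with its actions on the two categories. It thus matches the enhancements of $\varphi$ with the simple $\mathbb H\rtimes_{\kappa_\chi}\Gamma_\xi$-modules built from the $M_{\xi,\rho_0}$.

By Clifford theory, induction matches these with the simple $\mathbb H\rtimes_{\kappa_\chi}\Gamma_\chi$-modules which contain some $M_{\xi,\rho_0}$. Proposition 4.1.1 now gives the bijection. The statement on cuspidal support follows from (K1).

(b) Let $\Gamma_\varphi\subset\Gamma$ be the stabiliser of the orbit $W^\circ t_\varphi$. The natural map $S_\varphi\to W_{\mathcal T}/W^\circ=\Gamma$ has kernel $S^\circ$.

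Its image consists of the cosets containing an element which fixes both $\chi$ and the $C_\chi^\circ$-class of $\xi$. That class is determined by $W(\Phi_\chi)t_\varphi$, and $\chi$ is the unitary part of $t_\varphi$. So the image is $\Gamma_\varphi$, and
$$|S_\varphi|=|S^\circ|\,|\Gamma_\varphi| .$$

The central characters of the modules $\delta$ in (4.2) form the $\Gamma$-orbit of $W^\circ t_\varphi$. Each of these $[\Gamma:\Gamma_\varphi]$ central characters contributes the same amount to the sum. Only those $\delta$ with central character $W^\circ t_\varphi$ receive non-zero maps from $E_\xi$. By (4.1), the contribution of this central character is
$$\frac{\dim\operatorname{Hom}_{\mathbb H}(E_\xi,M_\chi)}{|S^\circ|}\,|\gamma(0,\mathfrak h^\vee,\psi)|=\frac{\dim\rho}{|S^\circ|}\,|\gamma(0,\mathfrak h^\vee,\psi)| .$$
Therefore
$$\operatorname{fdeg}(\pi)=|D|^{-1/2}\,\frac{\dim\rho}{|S_\varphi|}\;q^{a(\mathcal T)}\,|\gamma(0,\mathfrak h^\vee,\psi)| .$$
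Formula (3.5) completes the proof. ∎

**Example 4.3.2.** Let $G=E_8(\mathbb Q_2)$, $n=2$ and $Q(\alpha^\vee)=1$. Then $Y^\sharp=2Y$ and every $n_\alpha$ equals $2$, so $D=2^{248}$.

For simple $\alpha$, the elements $\tilde h_\alpha(a^2)$ generate a closed central subgroup of $\tilde T$ which meets $\mu_2$ trivially. So there is a genuine $\chi$ with all $\chi_\alpha=1$. For the principal $\xi$ we have $S_\varphi=1$. The corresponding representation has formal degree
$$2^{124}\,|\gamma(0,\mathrm{Ad}\circ\varphi,\psi)| .$$
Since $S_\varphi$ is trivial, no choice of enhancement can absorb the factor.

**Remark 4.3.3.** The bijection in Theorem 4.3.1(a) depends on the normalisations chosen in Propositions 3.3.1 and 4.1.1. The parameter $\varphi$ and the integer $\dim\rho$ do not. We make no claim about stability or endoscopic character identities. Formula (1.1) remains a conjecture for discrete series outside the principal series.
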